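# Pebbles, invertible maps and the isomorphism of higher-order tensors

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that, for every fixed $k$, isomorphism of $k$-tensors of side $n$ over $\mathbb F_q$ can be decided deterministically in time $q^{O(n)}$. The same bound holds for the equivalence of polynomials of bounded degree in $n$ variables. Such a bound was previously known only up to order three. Both results follow from a theorem on arbitrary groups acting on a finite vector space $V$: the orbit problem in any module of bounded tensor degree over $V$ can be solved in time polynomial in $|V|$. The algorithm extends the idea behind the invertible-map game of Dawar and Holm. It pebbles vectors until only matrices remain, and compares these by simultaneous similarity.

## 1 Introduction

A basic open problem in algebraic computation is to determine how quickly one can decide whether two tensors, or two polynomials, differ only by a change of basis. The question underlies Patarin's cryptographic schemes [18], and Grochow and Qiao [8] showed that many other isomorphism problems reduce to it. In dimension $n$ over $\mathbb F_q$, trying all changes of basis takes time $q^{O(n^2)}$. The natural target is $q^{O(n)}$, which is polynomial in the number of vectors.

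For tensors of order three, which are closely tied to finite groups, this target has recently been reached. Sun [23] was the first to lower the quadratic exponent, and Ivanyos, Mendoza, Qiao, Sun and Zhang [9] obtained $q^{\tilde O(n^{3/2})}$. Qiao and Zhang [19] then gave a polynomial-time isomorphism test for groups given by multiplication tables. From it, Zhang, Wang and Zhuang [24] derived polynomial-time tests for rings and bilinear maps, and so for 3-tensors.

Tensors of order $k\ge4$ can be reduced to 3-tensors [8], but the dimension grows. It has to: there are at least $q^{n^k-kn^2}$ isomorphism classes, so a faithful encoding by 3-tensors needs side $\Omega(n^{k/3})$. We know of no published worst-case bound better than $q^{O(n^2)}$ for 4-tensors or quartic forms. In this paper we prove the bound $q^{O(n)}$ for every fixed order and degree. The changes of basis may also be confined to any given group.

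Our starting point is the invertible-map game of Dawar and Holm [4]. There, pebbles fix some coordinates of a relation, the remaining coordinates index a tuple of matrices, and an exponential number of comparisons gives way to one test of simultaneous similarity [3]. We place the pebbles on vectors. Each pebble has $q^n$ possible replies, so we commit to one only when it shrinks the group of candidate isomorphisms by a comparable amount. The main step shows that, when no pebble does so, the tensor determines a subspace or a small set of subspaces. This shrinks the group without any branching.

Several other ideas are borrowed. The recursion on cosets, the halving of permutation domains and the dynamic programme over subsets are due to Luks [16, 17]. Working down a composition series is standard for $p$-groups [5]. The division into slices of high and low rank comes from [23, 9], and the use of algebras with involution from [2, 10]. Our reduction to classical groups follows Aschbacher [1], and depends on the classification of finite simple groups through [15]. We know [19] only from its description in [24] and claim no priority, for result or method, in order three. The proof of our main theorem uses neither paper.

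## 2 Preliminaries

Throughout, $k$ is fixed and $p$ is a prime. Constants may depend on $k$, and *bounded* means bounded in terms of $k$. Modules, dimensions, duals and tensor products are over $\mathbb F_p$ unless we say otherwise.

### 2.1 Transporters

Groups are permutation groups given by generators, and their linear and affine actions are given by matrices. If $H$ acts on an affine space $\mathbb A$, the module $S$ of translations is the *direction* of $\mathbb A$. The *transporter*
$$\mathrm{Trans}_H(a,b)=\{h\in H: ha=b\}$$
is empty or a coset of the stabiliser of $a$. We represent it by one element and generators of the stabiliser. If a transporter is given as a union of cosets, this representation is easily recovered.

A module has *degree at most $k$ over $V$* if each of its composition factors occurs in $(\mathbb F_p\oplus V\oplus V^*)^{\otimes k}$. This property passes to subgroups.

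We use the standard polynomial-time algorithms for permutation groups [21, 13]. They compute pointwise stabilisers and transporters, kernels, preimages, derived series, a minimal normal subgroup with its simple factors, and subgroups of polynomial index given by a membership test. A module with polynomially many elements can be added to the permutation domain.

**Lemma 2.1.** *Let $R\trianglelefteq H$ act on $\mathbb A$ by the translations in a subspace $S_0$. From $R$ and the transporter of $a$ to $b$ in $\mathbb A/S_0$, we can compute $\mathrm{Trans}_H(a,b)$ in time polynomial in $p$ and the input.*

*Proof.* Each coordinate of $R\to S_0$ is an action on $p$ points, so we can compute the kernel. By linear algebra, multiply each given generator by an element of $R$ so that it fixes $a$. These elements and the kernel generate the stabiliser. Correct the coset representative in the same way. □

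### 2.2 Matrices and subspaces

**Proposition 2.2** ([3, 20]). *Over $\mathbb F_p$, the following can be done deterministically in time polynomial in $p$ and the input: finding a simultaneous similarity between two tuples of matrices, if there is one; computing a composition series of a module; and computing the radical and the simple factors of an algebra.*

**Proposition 2.3** ([11]). *Given a space $\mathcal B$ of matrices over a finite field, the maximum of $\dim Z-\dim\mathcal BZ$ over subspaces $Z$ can be computed in deterministic polynomial time.*

The next lemma produces one term of a Harder–Narasimhan filtration, in the sense of [6]. We write $\mathbb E$ for an average.

**Lemma 2.4.** *Let $\mathcal W$ be a non-empty multiset of subspaces of $Z$, and let $s$ be a fixed positive integer. Among the subspaces $A$ that maximise*
$$\mathbb E_{W\in\mathcal W}\dim(A\cap W)-\tfrac1s\dim A$$
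*there is a largest one, $\mathrm{pop}_s(\mathcal W)$. It can be computed in time polynomial in $|Z|$ and $|\mathcal W|$.*

*Proof.* The function is supermodular, so a sum of maximisers is a maximiser.

Put $m=|\mathcal W|$. Let $\mathcal B$ be spanned by the maps $\bigoplus_W W^{\oplus s}\to Z^{\oplus m}$ that include one summand in one copy of $Z$. The image of a subspace is $A^{\oplus m}$, where $A$ is the sum of its projections. So Proposition 2.3 computes the maximum of $s\sum_W\dim(A\cap W)-m\dim A$. Adding a summand $\mathbb F_py$ to the source raises this maximum exactly when the non-zero vector $y$ lies in some maximiser. We try all $y$. □

In particular, $\mathrm{pop}_2(\mathcal W)$ minimises the average distance to the members of $\mathcal W$ in the metric $\dim(A+W)-\dim(A\cap W)$.

### 2.3 Classical groups

A *classical group* is one of $\mathrm{SL}_d(q)$, $\mathrm{SU}_d(\sqrt q)$, $\mathrm{Sp}_d(q)$ and $\Omega^\epsilon_d(q)$, acting irreducibly on its natural module $\mathbb F_q^d$. We only meet them for $d\ge d_0$, where $d_0$ is a constant much larger than all other bounded dimensions. We refer to [14] for their orders, automorphisms and minimal permutation degrees, and for Witt's theorem. We need two further results.

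**Proposition 2.5** (Lee and Liebeck [15]). *Let $G\le\mathrm{GL}_d(q)$ have a normal quasisimple subgroup $E$ that is absolutely irreducible. Then $|G|\le q^{6d}$, or $E$ is $\mathrm{Alt}_m$ on its deleted permutation module with $d\in\{m-1,m-2\}$, or $E$ is a classical group of dimension $d$ over a subfield of $\mathbb F_q$.*

**Proposition 2.6** (Jones and Parshall [12]). *If $E$ is a classical group of large dimension, other than a symplectic group in characteristic two, then $H^1(E,N)=H^1(E,N^*)=0$ for its natural module $N$.*

## 3 A game on linear groups

Our main result is the following theorem. Its proof is completed in Section 4.3.

**Theorem 3.1.** *For each $k$ there is a deterministic algorithm with the following behaviour. It is given a group $H$, a non-zero $H$-module $V$, an affine $H$-space $\mathbb A$ whose direction has degree at most $k$ over $V$, and points $a,b\in\mathbb A$. It computes $\mathrm{Trans}_H(a,b)$ in time polynomial in $|V|$ and the length of the input.*

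From now on, *polynomial* has the meaning it has in the theorem. The algorithm repeatedly replaces $H$ by a subgroup and branches over some of its cosets. We first say how much branching is allowed, and then reduce to a case in which $a$ and $b$ can be read as multilinear functions.

### 3.1 Positions and moves

A *position* consists of $H,\mathbb A,a,b$ and a list $\mathbf M=(M_1,\dots,M_k)$ of irreducible $H$-modules, called *legs*. We require the direction $S$ to be irreducible and to occur in the module $\mathcal T=M_1^*\otimes\dots\otimes M_k^*$ of $k$-linear forms.

For a non-trivial irreducible module $M$, put $n(M)=\dim M$ and $f(M)=\dim\mathrm{End}(M)$. For the trivial module both are $0$. Write $n_i=n(M_i)$ and $f_i=f(M_i)$, and number the legs so that $n_1$ is least.

Let $K\le H$. A $K$-composition factor $N$ of a leg $M$ is *major* if $n(N)>n(M)/2$. There is at most one major factor, and it occurs once. Hence there is a smallest $K$-submodule $M^+$ in which it occurs, and $N=M^+/M^-$ for the unique maximal submodule $M^-$ of $M^+$. Both submodules are invariant under $\mathrm{End}_H(M)$, so $f(M)$ divides $f(N)$.

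The *gain* $g(K)$ is the largest of the following numbers, where $N_i$ is the major factor of $M_i$:

- $n_i/2$, if $M_i$ has no major factor;
- $n_i-n(N_i)$ and $f(N_i)-f_i$, if it has one;
- $n(N_i)/2$, if there is a *new isomorphism*: $N_i\cong N_j$ although $M_i\not\cong M_j$, or $N_i\cong N_j^*$ although $M_i\not\cong M_j^*$.

A *move* consists of a proper subgroup $K$ and at most $p^{c\,g(K)}$ left cosets of $K$ that cover $\mathrm{Trans}_H(a,b)$. Here $c$ is a sufficiently large constant. A move with a single coset is always allowed.

To bound the total gain, we give a list a *bonus*. It has a term $f_i$ for each $i$. It also has a term for each pair of entries of $(M_1,\dots,M_k,M_1^*,\dots,M_k^*)$, equal to their common value of $n$ if they are isomorphic and to $0$ otherwise. Each index is involved in at most $4k$ terms. Put
$$\sigma(\mathbf M)=(8k+1)\sum_i n_i-\text{bonus}\ \ge 0.$$

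**Lemma 3.2.** *If $\mathbf N$ consists of one $K$-composition factor $N_i$ of each leg, then $\sigma(\mathbf N)\le\sigma(\mathbf M)-g(K)/2$.*

*Proof.* Let $\delta_i=n_i-n(N_i)$. If all factors involved in a bonus term are major, the term falls by at most $\delta_i$, since fields and isomorphisms are inherited. Otherwise some index involved has $\delta_i\ge n_i/2$, and the term falls by at most $2\delta_i$. So $\sigma(\mathbf M)-\sigma(\mathbf N)$ is at least $\sum\delta_i$ plus all increases in bonus terms.

If $\mathbf N$ takes major factors in the one or two legs that define $g(K)$, this is at least $g(K)$. If not, one of these legs has $\delta_i\ge n_i/2\ge g(K)/2$. □

### 3.2 Reduction to classical groups

Put two legs in the same *class* if they are isomorphic or dual. The list of legs is *classical* if the following hold.

1. On each leg $M$, the image of $H$ normalises and contains a classical group $E$ over $\mathbb F_q=\mathrm{End}_H(M)$, of dimension at least $d_0$.
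2. Either $E$ is special linear and $M\not\cong M^*$, or $H$ preserves the form defining $E$.
3. The image of $H$ on all legs contains the direct product $L$ of these groups, one for each class, each acting trivially on the other classes.

**Lemma 3.7** below will use this structure. First we show that it can be reached at an acceptable cost.

**Lemma 3.3.** *Suppose that no leg is trivial. In polynomial time we can find $K\le H$ of index $p^{O(g(K))}$ such that either $g(K)\ge n_1/4$, or the legs remain irreducible and form a classical list for $K$.*

*Proof.* Consider a leg $M$ of dimension $n$, and let $G\le\mathrm{GL}_d(q)$ be the absolutely irreducible image of the current group. We use two kinds of step. A *large step* passes to a subgroup of index $|M|^{O(1)}$ and gain at least $n/4$. A *field step* passes to a normal subgroup of index at most $r$ that centralises an extension of $\mathbb F_q$ of degree $r>1$ acting on $M$.

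If $|G|\le|M|^{c_0}$, for a large constant $c_0\ge d_0$, the kernel on $M$ is a large step. So assume otherwise; then $d\ge d_0$. Let $Z$ be the group of scalars in $G$, let $N/Z$ be minimal normal in $G/Z$, and let $B$ be the $\mathbb F_q$-span of $N$. By Clifford's theorem, $B$ is semisimple.

*The centre of $B$ is larger than $\mathbb F_q$.* If it has $t>1$ primitive idempotents, $G$ permutes them transitively. The stabiliser of a set of $\lfloor t/2\rfloor$ of them has index at most $2^t$ and no composition factor of dimension above $2n/3$. This is a large step. If the centre is a field, its centraliser is a field step.

*$B$ is central simple of degree strictly between $1$ and $d$.* Either $B$ or its centraliser algebra has degree $r$ with $1<r\le\sqrt d$. The subgroup of $G$ centralising that algebra has index at most $q^{r^2}\le|M|$. For this subgroup $M$ is a sum of $r$ isomorphic modules, so we have a large step.

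*$N$ is absolutely irreducible.* If $N/Z$ were abelian, it would have order $d^2$. As $G/Z$ acts faithfully on $N$ and trivially on $Z$, we would get $|G|\le q\,d^{O(\log d)}$, which is excluded. So $N$ is a central product of $Z$ and $t\le\log_2d$ quasisimple groups. If $t>1$, pass to the normaliser of one of them and apply the previous case to its span.

If $t=1$, apply Proposition 2.5 to the quasisimple group $E$. In both remaining cases $|G:E|\le|M|^{O(1)}$. If $E=\mathrm{Alt}_m$, take a vector with $\lfloor m/5\rfloor$ coordinates $1$, as many coordinates $-1$, and the rest $0$. Its stabiliser in $E$ preserves the set of zero coordinates, so has no composition factor of dimension above $3n/4$. We find such a large step by trying all vectors. If $E$ is classical over a proper subfield, then $M$ is a sum of several isomorphic $\mathbb F_pE$-modules, and $E$ is a large step. Otherwise condition 1 holds for $M$.

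Suppose that condition 1 holds for all legs. The last derived subgroup $L$ of the image on all legs is a perfect subdirect product of quasisimple groups. It is therefore a central product of quasisimple components, exactly one of which acts on each leg. Isomorphisms between simple classical groups of large dimension come from semilinear maps and duality. So legs with the same component are isomorphic or dual as $L$-modules.

If two of the legs and their duals are isomorphic for $L$ but not for the current group, the stabiliser of an $L$-isomorphism has index below $q$ and is a large step. Otherwise every such $L$-isomorphism is equivariant, as the homomorphism spaces are lines over $\mathbb F_q$. This gives conditions 2 and 3. In characteristic two, the quadratic form is preserved because it is the only $E$-invariant one with its polar form.

We repeat field steps until the list is classical, a large step is found, or some leg becomes reducible. In the last case that leg has no major factor, by Clifford's theorem. Let $K$ be the final group. The field steps on $M_i$ have total index at most $f(N_i)/f_i$ if $M_i$ has a major factor $N_i$ for $K$, and at most $n_i$ in any case. Either way this is at most $p^{2g(K)}$. A final large step contributes $p^{O(g(K))}$. □

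### 3.3 From points to multilinear functions

Call a position *reduced* if its legs form a classical list, $S$ does not have degree at most $k-1$ over $\bigoplus M_i$, the kernel of $H$ on the legs acts trivially on $\mathbb A$, and $H$ does not fix $a$. Fix a reduced position with $k\ge2$.

A point of $\mathbb A$ is not yet a tensor, because $S$ is only a subquotient of $\mathcal T$ and $\mathbb A$ need not have a fixed point. We show that it can still be evaluated on mutually orthogonal vectors.

For each class, choose a leg $M$ in it. Take the space $M$ with its invariant sesquilinear form or, in the special linear case, $M\oplus M^*$ with its natural pairing. Let $(Y,\beta)$ be the orthogonal sum of these spaces, each over its own field $\mathbb F_q$. Identify every leg with one of the summands $M$ or $M^*$. All vectors below lie in such summands. Spans $\langle\cdot\rangle$ and independence refer to their fields.

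A tuple $x\in\prod M_i$ is *orthogonal* if $\beta(x_i,x_j)=0$ for $i\ne j$. It is *separated* if its entries are also independent.

A *frame* is a non-degenerate subspace $U$ within one class, spanned by boundedly many vectors, that meets each leg of the class in $\mathbb F_q$-dimension at least $8$. Let $E(U)\le L$ be the classical group on $U$, acting trivially on $U^\perp$. We use the following fact repeatedly.

> **(F)** If $A$ and $B$ are orthogonal subspaces spanned by boundedly many vectors, $A$ lies in one class and $A\cap B=0$, then $A$ lies in a frame orthogonal to $B$.

Indeed, $A$ lies in a complement to the radical of $B^\perp$, and that complement is non-degenerate and large.

Given an orthogonal tuple $x$, choose an orthogonal tuple $z$ whose entries are orthogonal to all $x_i$ and independent modulo their span. Let $x_I$ agree with $x$ on $I$ and be zero elsewhere. The tuples $z+x_I$ are separated, and every multilinear form $T$ satisfies
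$$T(x)=\sum_{I\subseteq[k]}(-1)^{k-|I|}\,T(z+x_I).\tag{1}$$

**Lemma 3.4.** *Let $U_1,\dots,U_k$ be mutually orthogonal frames, with $U_i$ in the class of $M_i$. Let $e_i\in\mathbb F_p[E(U_i)]$ act as the identity on $U_i$ and as zero on trivial modules. Then $e_1\cdots e_k$ does not annihilate $S$.*

*Proof.* Extend scalars to $\overline{\mathbb F}_p$. On each class, $H$ acts through an algebraic group $\mathrm{GL}_d$, $\mathrm{Sp}_d$ or $\mathrm O_d$. The module $\mathcal T$ becomes a sum of products of Frobenius twists $X^{[t]}$. There is one factor for each class and each $t\ge0$ with $p^t<q$, or $p^t<\sqrt q$ in the unitary case. Each $X$ is a tensor product of natural modules and their duals, and there are $k$ of these in all.

Write $|\lambda|$ for the sum of the absolute values of the coordinates of a weight. A product of $m$ natural modules and duals has composition factors $L(\lambda)$ with $|\lambda|\le m$. Each of these occurs in such a product of length $|\lambda|$. For $\mathrm O_d$ with $p$ odd, only one extension of $L(\lambda)$ from $\mathrm{SO}_d$ occurs here. The other has characters of the diagonal group $\{\pm1\}^d$ that involve at least $d-k$ coordinates.

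If $\lambda$ is not $p$-restricted, Steinberg's tensor product theorem [22] writes $L(\lambda)$ as a twisted product of smaller total length. Since $S$ does not have degree at most $k-1$, each constituent of $S$ therefore occurs in a product $\bigotimes L(\lambda)^{[t]}$ with all $\lambda$ restricted and $\sum|\lambda|=k$. By Steinberg's restriction theorem this product is irreducible for $L$, so it is the constituent.

For a restricted partition $\lambda$ of $r\le m$, the simple $\mathrm{GL}_m$-module of highest weight $\lambda$ has $(1^r,0,\dots,0)$ as a weight [7, §6.4]. Apply this to the Levi subgroup $\mathrm{GL}_{\lfloor d/2\rfloor}$, or to two such blocks for the positive and negative parts of a weight of $\mathrm{GL}_d$. Each $L(\lambda)$ then has a weight with exactly $|\lambda|$ non-zero coordinates, all $\pm1$.

Choose the tori and permute coordinates so that these $k$ coordinates belong to the $k$ different frames. A vector of the resulting weight lifts to a sum of tensors with exactly one factor in each frame. So $e_1\cdots e_k$ fixes it. □

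**Lemma 3.5.** *There is an equivariant linear injection $s\mapsto T_s$ of $S$ into the space of restrictions of $k$-linear forms to orthogonal tuples.*

*Proof.* Write $S=P/P'$ with $P'\subset P\subseteq\mathcal T$, and choose frames as in Lemma 3.4. By the density theorem, any $\mathbb F_q$-linear map of $U_i$ that preserves the summands is induced by an element $e_i\in\mathbb F_p[E(U_i)]$ that kills trivial modules. A product $e=e_1\cdots e_k$ of such elements acts on $\bigotimes M_i$ by keeping the part with one factor in each frame and applying $e_i$ to the factor in $U_i$.

Write each identity map as a sum of maps of rank one. By Lemma 3.4 we can choose the $e_i$ with images $\langle x_i\rangle$ so that $P\circ e\not\subseteq P'$. After renumbering the frames, $x_i\in M_i$. Put $\xi=x_1\otimes\dots\otimes x_k$.

Let $\mathcal R$ be the algebra generated by scalar multiplications on single legs and permutations of equal legs. It commutes with $H$, and $\mathcal R\xi$ contains the image of $e$. If every $T\in P$ agreed on $\mathcal R\xi$ with some $T'\in P'$, we would have $T\circ e=T'\circ e\in P'$. So there is $r\in\mathcal R$ such that $P'$ vanishes at $r\xi$ and $P$ does not.

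The $L$-images of $\xi$ span $\bigotimes(U_i\cap M_i)$. By Witt's theorem their span contains the product of every separated tuple, and by (1) that of every orthogonal tuple. Thus $T\mapsto T\circ r$, followed by restriction to orthogonal tuples, kills $P'$ but not $P$. □

**Lemma 3.6.** *Let $Z_0$ be an $\mathbb F_q$-subspace of large codimension in $Z$. Let $\varphi$ be defined on $Z\setminus Z_0$ and additive on pairs that are independent modulo $Z_0$. Then $\varphi(z+x)-\varphi(z)$ is the same for all $z\notin Z_0+\langle x\rangle$, and defines an additive extension of $\varphi$ to $Z$.*

*Proof.* If $z,z'$ are independent modulo $Z_0+\langle x\rangle$, then
$$\varphi(z+x)+\varphi(z')=\varphi(z+z'+x)=\varphi(z'+x)+\varphi(z).$$
Any two choices of $z$ can be compared with a third in this way. Additivity follows by telescoping. □

**Lemma 3.7.** *The map of Lemma 3.5 is the linear part of an equivariant affine injection $v\mapsto T_v$ from $\mathbb A$ to the functions on orthogonal tuples that are additive in each entry. A pair of maps with these properties can be found in polynomial time.*

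*Proof.* Let $x$ be separated. By (F), choose orthogonal frames $U\ni x_1$ and $U'\ni x_2$, both orthogonal to $x_3,\dots,x_k$. Consider
$$S\to(U\cap M_1)^*\otimes(U'\cap M_2)^*,\qquad s\mapsto T_s(\cdot,\cdot,x_3,\dots,x_k).$$
Neither tensor factor has fixed vectors. By the Künneth formula, the target has zero first cohomology for $E(U)\times E(U')$. So the map is the linear part of an affine map on $\mathbb A$ that is equivariant for this group. Define $T_v(x)$ by evaluating the image of $v$ at $(x_1,x_2)$.

Evaluating only at $x_2$ gives an $E(U)$-equivariant affine map to $(U\cap M_1)^*$. Such a map is determined by its linear part, as there are no fixed vectors. So $T_v(x)$ does not depend on $U'$ when $U$ is given. Likewise it does not depend on $U$ when $U'$ is given.

Two choices $U,\tilde U$ therefore give the same value if $x_2\notin U+\tilde U+\langle x_3,\dots,x_k\rangle$, since (F) then supplies a common $U'$. In general, let $\Sigma$ be the span of both frames and all $x_i$. Extend $x_1$ to a basis of $U$. To the other basis vectors add independent vectors from a totally isotropic subspace of $\Sigma^\perp$ that meets $\Sigma$ trivially. The resulting frame meets $\Sigma$ in $\langle x_1\rangle$, so it can be compared with both $U$ and $\tilde U$. Hence $T_v(x)$ is well defined, and for that reason equivariant.

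Suppose that $x$ stays orthogonal when $x_j$ is replaced by $x_j'$, and that $x_1,\dots,x_k,x_j'$ are independent. Then $T_v$ is additive on the pair $x_j,x_j'$. For $j=1$, choose $U$ to contain both. For $j>1$, choose $U$ orthogonal to both and use uniqueness.

Now define $T_v$ on all orthogonal tuples by (1). By Lemma 3.6, the value does not change when one entry of $z$ is changed. Any two choices of $z$ are linked by such changes, through a third that is orthogonal to and independent of both. The same lemma shows that this extends $T_v$ and is additive in each entry.

Equivariance, additivity and the condition on the linear part form a linear system of polynomial size. Any solution with non-zero linear part is injective, since $S$ is irreducible. □

## 4 Playing from a reduced position

For $k=2$ the points of a reduced position are essentially matrices, and we compute the transporter outright. For larger $k$ we place one pebble and use induction.

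### 4.1 Invertible maps

The next lemma follows [2, 10]. We include a proof that covers characteristic two.

**Lemma 4.1.** *Given tuples $(B_j)$ and $(B_j')$ of bilinear forms on $Z$, the set of $g\in\mathrm{GL}(Z)$ with $g^{\mathsf T}B_jg=B_j'$ for all $j$ can be computed in time polynomial in $|Z|$ and the input.*

*Proof.* Append the transposes to both tuples. Apply the simultaneous similarity test to the matrices $\left(\begin{smallmatrix}0&B_j\\0&0\end{smallmatrix}\right)$ and their primed versions, together with a coordinate projection of $Z\oplus Z$. Either there is no isometry, or we find invertible $g,h$ with $h^{\mathsf T}B_j'g=B_j$. After replacing $B_j'$ by $g^{\mathsf T}B_j'g$, we have $B_j'=y^{\mathsf T}B_j=B_jy$ for an invertible $y$.

The pairs $(u,v)$ with $v^{\mathsf T}B_j=B_ju$ for all $j$ form a subalgebra $\mathcal A$ of $\mathrm{End}(Z)\times\mathrm{End}(Z)^{\mathrm{op}}$. It has the involution $(u,v)^*=(v,u)$ and contains $e=(y,y)$. The map $g\mapsto(g,yg^{-1})$ identifies the required isometries with the units $w$ satisfying $w^*w=e$. We solve this equation modulo successive powers of the radical $J$.

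Modulo $J$, a pair of simple factors exchanged by the involution contributes a general linear group. An invariant simple factor asks for the isometries between two non-degenerate symmetric, alternating or Hermitian forms. These are given by the usual normal forms and generators. For a non-alternating symmetric form in characteristic two, the group is symplectic in odd dimension. In even dimension it is the stabiliser of a vector in the group of one dimension higher.

Suppose we have a solution modulo $J^i$ and the group $G_i=\{w:w^*w\equiv1\bmod J^i\}$. Using the solution, arrange that $e\equiv1\bmod J^i$. Let $D$ be the space of self-adjoint elements of $J^i/J^{i+1}$, and let $D_0\subseteq D$ consist of the elements $z+z^*$. We need the transporter from $1$ to $e$ for the affine action $z\mapsto w^*zw$ of $G_i$ on $1+D$.

The normal subgroup $1+J^i$ acts by the translations in $D_0$. On $D/D_0$ the expression $w^*zw$ is additive in $w$, so $D/D_0$ is an $\mathcal A/J$-module. It is a direct sum of simple modules, each with at most $|Z|$ elements. The transporter modulo $D_0$ is thus a pointwise transporter in a permutation action of polynomial degree. Lemma 2.1 completes the step. □

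**Lemma 4.2.** *In a reduced position with $k=2$, the transporter can be computed in polynomial time.*

*Proof.* We first show that $T_v$ extends to a bilinear form. This is immediate if $\beta$ vanishes on $M_1\times M_2$. Otherwise identify $M_2^*$ with $M_1$ by the trace of $\beta$. The extensions of $T_v(x,\cdot)$ to $M_2$ form a coset $\Lambda(x)$ of $\langle x\rangle$, and $\Lambda(x+x')\subseteq\Lambda(x)+\Lambda(x')$.

Fix $u\ne0$ and $\ell_0\in\Lambda(u)$. For $x\notin\langle u\rangle$ there is exactly one $\ell(x)\in\Lambda(x)$ with $\ell(x)+\ell_0\in\Lambda(x+u)$. Let $x,x',u$ be independent and put $w=\ell(x)+\ell(x')$. The point $w+\ell_0$ lies in the planes $\Lambda(x+u)+\Lambda(x')$ and $\Lambda(x)+\Lambda(x'+u)$, whose intersection is $\Lambda(x+x'+u)$. Hence $w$ lies in the planes $\Lambda(x+x'+u)-\Lambda(u)$ and $\Lambda(x)+\Lambda(x')$, whose intersection is $\Lambda(x+x')$. So $w=\ell(x+x')$.

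By Lemma 3.6, $\ell$ extends to an additive map. For $x\in\langle u\rangle$ we have $\ell(x)\in\Lambda(x)+\langle z\rangle$ for all $z\notin\langle u\rangle$, so again $\ell(x)\in\Lambda(x)$. This gives the bilinear form.

Two extensions differ by an additive map that preserves every line, hence by a scalar. So $T_v$ has at most $q$ extensions, and linear algebra finds them. Fix an extension $B$ of $T_a$. The transporter is the union of the sets $\mathrm{Trans}_H(B,B')$ over the extensions $B'$ of $T_b$.

Let $I$ be the group of linear maps of $Y$ that preserve $\beta$, the summands and their field structures. Each condition says that a bilinear form is preserved, since an endomorphism $\theta$ can be encoded by the trace of $\beta(\theta\cdot,\cdot)$. So Lemma 4.1 computes $\mathrm{Trans}_I(B,B')$. The image of $H$ contains $L$ and so has polynomial index in $I$. We intersect with that image and pull back. □

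### 4.2 Analysis of a single pebble

Put $\varepsilon=1/(100k)$. We need one more fact about orthogonal tuples.

**Lemma 4.3.** *For $j=2,\dots,k$, let $P_j\subseteq M_j$ be an $\mathbb F_q$-subspace of codimension at most $3\varepsilon n_1$ over $\mathbb F_p$. Any choice of cosets of the $P_j$ has mutually orthogonal representatives. Any two such tuples of representatives are linked, through others, by changing one entry at a time.*

*Proof.* Let $W\subseteq Y$ be the sum of the annihilators of the $P_j$, each taken in the summand dual to $M_j$. It occupies at most a tenth of the dimension of each summand. Call vectors *free* if they are independent modulo $W$.

The non-trivial orthogonality conditions imposed by boundedly many free vectors are independent on each $P_j$. So every coset of $P_j$ contains a vector that is orthogonal to them and keeps the collection free. Choosing entries in turn proves existence.

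Given two tuples $y,y'$, first make all their entries jointly free. To do so, add to each entry in turn a suitable vector of $P_j$ orthogonal to the other entries of its tuple. Then choose free representatives $y_2'',\dots,y_k''$ in turn, with $y_j''$ orthogonal to $y_l''$ for $l<j$ and to $y_l,y_l'$ for $l>j$. Both tuples can be changed into $y''$ from left to right. □

**Lemma 4.4.** *Let $k\ge3$ and assume Theorem 3.1 for $k-1$. In a reduced position, a move can be found in polynomial time.*

The proof looks for a pebble that gains enough to pay for its replies. If there is none, every slice of $T_a$ is stabilised by large classical groups. Either some slice reveals a larger field, which we can almost recover without the pebble, or every slice depends on few coordinates. In the second case we show that the slices must share coordinates.

*Proof.* By the case of degree two, we can transport a subspace of a module $Z$ of polynomial size under any group $G$. Represent it by an injection $\mathbb F_p^m\to Z$, and act with $G\times\mathrm{GL}_m(p)$.

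We can also transport a set $\mathcal G$ of at most $\dim Z$ subspaces. Fix $\Gamma\in\mathcal G$. The transporter from $\mathcal G$ to $\mathcal G'$ is the union, over $\Gamma'\in\mathcal G'$, of the elements that take $\mathcal G\setminus\{\Gamma\}$ to $\mathcal G'\setminus\{\Gamma'\}$ and $\Gamma$ to $\Gamma'$. Dynamic programming over pairs of subsets takes polynomial time.

Below we apply equivariant constructions to both $a$ and $b$. If one succeeds for $a$ but fails for $b$, the transporter is empty and there is nothing to cover.

**Placing the pebble.** For non-zero $x\in M_1$, write $T_x$ for the slice $T_a(x,\cdot,\dots,\cdot)$. Let $K_x$ be the stabiliser of the pair $(x,T_x)$. For $v\in\mathbb A$, put
$$X(v)=\{h\in H: hT_x=T_v(hx,\cdot,\dots,\cdot)\}.$$
Then $X(hv)=hX(v)$, and $X(b)$ is a union of at most $|M_1|$ cosets of $K_x$ that covers the transporter. The slices at $x$ of the points of $\mathbb A$ form an affine space for the stabiliser of $x$. Its direction consists of restrictions of $(k-1)$-linear forms. So induction computes $K_x$, $X(a)$ and $X(b)$.

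If $g(K_x)\ge\varepsilon n_1$, we have a move. Otherwise every leg has a major factor $N_i$. Apply Lemma 3.3 to $K_x$ and the list $\mathbf N$ of these factors, obtaining $K\le K_x$.

The gain of $K$ over $\mathbf M$ is at least half its gain over $\mathbf N$. Indeed, either a leg defining the latter has lost its major factor, or the corresponding number for $\mathbf M$ is at least as large. Hence $|K_x:K|\le p^{O(g(K))}$, and if $g(K)\ge\varepsilon n_1$ we again have a move.

We try every $x$. So we may assume, for every $x$, that $g(K)<\varepsilon n_1$ and that $\mathbf N$ is a classical list for $K$. Each $N_i$ then has codimension below $\varepsilon n_1$, and there is no new isomorphism.

**Claim 1.** *If, for some $x$ and some leg $M$, the major factor $N$ has a larger endomorphism field for $K$ than $M$ has for $H$, then we can find a move.*

*Proof of claim.* Let $n=\dim M$, let $\alpha$ generate $\mathrm{End}_K(N)$ over $\mathbb F_p$, and put
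$$\Gamma(\alpha)=\{(y,z)\in M^+\oplus M^+: z\equiv\alpha y\bmod M^-\}.$$
The family $\mathcal F(v)=\{h\Gamma(\alpha):h\in X(v)\}$ depends equivariantly on $v$ and has $p^{O(n_1)}$ members.

Take $\Gamma_1,\Gamma_2\in\mathcal F(a)$, and let $K'$ be their common stabiliser. At most $|\mathcal F(b)|^2$ cosets of $K'$ cover the transporter. So we have a move unless $g(K')<\varepsilon n_1$, which we assume for all pairs.

The major $K'$-factor $N'$ of $M$ then occurs in the sections on which $\Gamma_1$ and $\Gamma_2$ are defined. The two relations induce elements $\alpha_1,\alpha_2$ of the field $\mathrm{End}_{K'}(N')$, both with the minimal polynomial of $\alpha$. Apply the exact functor $\mathrm{Hom}(Q,-)$, where $Q$ is the projective cover of $N'$. It turns $\Gamma_i$ into the line of slope $\alpha_i$ in a plane over that field.

If $\alpha_1=\alpha_2$, it follows that $N'$ does not occur in $(\Gamma_1+\Gamma_2)/(\Gamma_1\cap\Gamma_2)$, and the two subspaces are at distance below $2\varepsilon n_1$. If $\alpha_1\ne\alpha_2$, it occurs twice, and the distance exceeds $n$. So being at distance below $2\varepsilon n_1$ is an equivalence relation on $\mathcal F(a)$.

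Taking $\Gamma_1=\Gamma(\alpha)$, the same argument puts every member within $2\varepsilon n_1$ of some $\Gamma(\alpha^{p^j})$. Hence there are at most $n$ equivalence classes. Let $\mathcal G(a)$ be the set of subspaces obtained by applying $\mathrm{pop}_2$ to each class. Each of them is within $2\varepsilon n_1$ of a member of $\mathcal F(a)$.

Suppose that $H$ preserved $\mathcal G(a)$. The classical group on $M$ has no non-trivial action on $n$ points, so it would fix each member. Its submodules of $M\oplus M$ are $0$, $0\oplus M$, $M\oplus M$ and the graphs of scalars in $\mathbb F_q$. These are $H$-invariant and, as $\alpha\notin\mathbb F_q$, at distance at least $n/2$ from $\Gamma(\alpha)$. This is a contradiction. So the transporter from $\mathcal G(a)$ to $\mathcal G(b)$ is a move with at most one coset. ◁

From now on assume that no field grows. For $j\ge2$, put $Z_j(x)=M_j\cap x^\perp$. Let $P_j(x)$ be the smallest $K_x$-submodule of $M_j$ in which $N_j$ occurs. It is an $\mathbb F_q$-subspace of codimension below $\varepsilon n_1$.

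**Claim 2.** *We have $P_j(x)\subseteq Z_j(x)$. Moreover, $T_x$ extends to a multilinear form $\hat T_x$ on $\prod_{j\ge2}Z_j(x)$ that vanishes whenever its $j$-th entry lies in $P_j(x)$.*

*Proof of claim.* Fix a class, a major factor $N$ in it, and the classical group $E$ that $K$ induces on $N$. If $E$ is symplectic in characteristic two, replace it by a subgroup $\Omega^+$ of the same dimension. Let $K_0\le K$ be minimal among the subgroups that induce $E$ on $N$ and act trivially on the major factors of the other classes. By minimality, $K_0$ is perfect.

By Zsigmondy's theorem and the order formulae, some prime $\ell$ divides $|E/Z(E)|$ but does not divide $|\mathrm{GL}_m(p)|$ for $m\le n_1/4$. By minimality, $K_0$ is generated by its $\ell$-elements. So it acts trivially on all non-major factors of all legs.

A cocycle $K_0\to N$ gives a homomorphism $K_0\to N\rtimes E$ whose image meets $N$ in $0$ or $N$. In the second case the preimage of $E$ would contradict minimality. So the cocycle comes from $E$, and Proposition 2.6 gives $H^1(K_0,N)=0$. The same holds for $N^*$, and $H^1(K_0,\mathbb F_p)=0$.

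It follows that each leg of the class is the direct sum of its major factor and a trivial $K_0$-module, and that the other legs are trivial. Thus $U=[Y,K_0]$ is non-degenerate, and $K_0$ acts trivially on $U^\perp$, which contains $x$. Since there is neither a new isomorphism nor a larger field, $K_0$ acts on $U$ as a classical group for the restriction of $\beta$.

Let $M_j$ be in this class, and fix mutually orthogonal values for the other entries of $T_x$. We obtain a functional on the vectors $u\in U\cap M_j$ orthogonal to them. If $u$ is outside the span of their projections to $U$, then by (F) it lies in a frame $U'\subseteq U$ orthogonal to them. The elements of $K_0$ acting only on $U'$ fix the functional, so it vanishes on $U'\cap M_j$. These vectors $u$ span its domain. Hence $T_x$ vanishes on every orthogonal tuple whose $j$-th entry lies in $U$.

Do this for every class. By Lemma 4.3, the value of $T_x$ depends only on the cosets of its entries modulo the spaces $U\cap M_j$, and all cosets in the $Z_j(x)$ occur. This defines $\hat T_x$. It is additive in each entry, because we may choose the representatives of the other entries first.

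By Lemma 4.3 again, $T_x$ has only one multilinear extension that vanishes in each entry on an $\mathbb F_q$-subspace of codimension at most $\varepsilon n_1$. So $\hat T_x$ is $K_x$-invariant. It therefore vanishes on the span of the $K_x$-images of $U\cap M_j$. That span is $P_j(x)$, and it is orthogonal to $x$. ◁

Let $W_j(x)\subseteq M_j^*$ be the annihilator of $P_j(x)$. For $x=0$ put $P_j(x)=M_j$ and $\hat T_x=0$. Let $A_j$ be $\mathrm{pop}_{10}$ of the multiset $\{W_j(x):x\in M_1\}$. Then $A_j$ depends equivariantly on $a$, and $\dim A_j\le10\varepsilon n_1<n_j$.

**Claim 3.** *At least one of $A_2$ and $A_3$ is non-zero.*

*Proof of claim.* Suppose not. Then $\mathbb E_{x'}\dim(A\cap W_j(x'))\le\frac1{10}\dim A$ for $j=2,3$ and all $A\subseteq M_j^*$.

Fix $x$, and let $\overline W(x')$ be the image of $W_j(x')$ in $Z_j(x)^*$. The kernel of $M_j^*\to Z_j(x)^*$ is at most an $\mathbb F_q$-line. So the preimage of a non-zero $\mathbb F_q$-subspace $A$ has at most twice its dimension, and
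$$\mathbb E_{x'}\dim(A\cap\overline W(x'))\le\tfrac15\dim A.$$
This then holds for all $\mathbb F_p$-subspaces, because $\mathrm{pop}_5$ of the $\overline W(x')$ is invariant under scalars.

Let $R$ be any vector space and $B\subseteq Z_j(x)^*\otimes R$. Filter $B$ by a complete flag of $R$, and apply the last inequality to each graded piece. This gives
$$\mathbb E_{x'}\dim\bigl(B\cap(\overline W(x')\otimes R)\bigr)\le\tfrac15\dim B.\tag{2}$$

Let $r(x)$ be the rank of $\hat T_x$ as a bilinear form on $Z_2(x)\times\bigotimes_{j\ge3}Z_j(x)$. Apply (2) to its column space and to its row space. It shows that restricting one leg $j\in\{2,3\}$ to $Z_j(x)\cap P_j(x')$ loses on average at most a fifth of the rank.

Restricting any other leg $l$ to $x'^\perp$ loses nothing, unless $x'$ is orthogonal to $P_l(x)$ but not to $M_l$. This happens for some $l$ with probability at most $kp^{(\varepsilon-1)n_1}\le\frac1{10}$. So the combined restriction leaves average rank at least $\frac7{10}r(x)$.

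On $\prod_j(Z_j(x)\cap Z_j(x'))$ we have $\hat T_{x+x'}=\hat T_x+\hat T_{x'}$. Indeed, this holds on orthogonal tuples, and Lemma 4.3 applies to the spaces $P_j(x)\cap P_j(x')\cap P_j(x+x')$.

The sum equals $\hat T_x$ when the entry in leg 2 lies in $P_2(x')$. It equals $\hat T_{x'}$ when the entry in leg 3 lies in $P_3(x)$. It is zero when both hold. Its matrix is therefore block triangular, and its rank is at least the sum of the ranks of these two restrictions.

Average over independent uniform $x$ and $x'$. Since $x+x'$ is also uniform,
$$\mathbb E\,r\ \ge\ \tfrac7{10}\,\mathbb E\,r+\tfrac7{10}\,\mathbb E\,r.$$
So every $r(x)$ is zero and $T_a=0$. By Lemma 3.7, $H$ then fixes $a$, which is impossible in a reduced position. ◁

Thus some $A_j$ is a proper non-zero subspace of the irreducible module $M_j^*$. Its stabiliser is a proper subgroup. The transporter from $A_j$ to the corresponding subspace for $b$ is a move with at most one coset. □

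### 4.3 Complexity of the algorithm

*Proof of Theorem 3.1.* We use induction on $k$. The algorithm carries a list of $k$ modules, possibly reducible, such that every composition factor of the direction $S$ occurs in the tensor product of their duals. Initially each is $\mathbb F_p\oplus V\oplus V^*$. It takes the first of the following steps that applies.

1. If $H$ fixes $a$, return $H$ if $a=b$ and the empty set otherwise.
2. If $S$ has a proper non-zero submodule $S_0$, solve the problem in $\mathbb A/S_0$. If the answer is a coset $hK$, solve the problem for $K$ and the points $a,h^{-1}b$ in $a+S_0$, and multiply by $h$.

Otherwise $S$ is irreducible, and we obtain a position by replacing each module with a suitable composition factor. If $k=1$, then $|\mathbb A|\le|V|$ and we finish directly. For $k\ge2$ we continue.

3. If $S$ has degree at most $k-1$ over the sum of the legs, use induction. This covers trivial legs.
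4. The kernel of $H$ on the legs acts on $\mathbb A$ by the translations in a submodule of $S$. If this is non-zero it is all of $S$, and Lemma 2.1 gives the answer.
5. If Lemma 3.3 returns a proper subgroup, all its cosets form a move.
6. Otherwise the position is reduced. If $k=2$, Lemma 4.2 gives the answer. If $k\ge3$, Lemma 4.4 gives a move.

After a move with cosets $h_iK$, we solve the problems for $K$ and the points $a,h_i^{-1}b$. We multiply the answers by the $h_i$ and take their union.

Let $\sigma$ be the maximum of $\sigma(\mathbf N)$ over lists of composition factors of the current modules. By Lemma 3.2 it never increases, and a move lowers it by at least $g(K)/2$. Step 2 divides $\dim S$ between two calls. So, by induction, the recursion has at most $\dim S\cdot p^{2c\sigma}$ leaves. Initially $\sigma=O(\dim V)$, so this number is polynomial.

Each call lowers $\dim S$ or passes to a proper subgroup, so the depth is at most $\dim S+\log_2|H|$. The work at each node is polynomial, including the calls to the algorithm for $k-1$. □

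## 5 Application to tensor and polynomial isomorphism

**Theorem 5.1.** *For every fixed $k$, the following problems can be solved deterministically in the stated time, and the coset of all solutions can be computed.*

1. *Isomorphism of two tensors in $(\mathbb F_q^n)^{\otimes k}$ under $\mathrm{GL}_n(q)^k$, in time $q^{O(n)}$.*
2. *Linear or affine equivalence of two polynomials of degree at most $k$ in $n$ variables over $\mathbb F_q$, in time $q^{O(n)}$.*
3. *Equivalence of two polynomial maps $\mathbb F_q^n\to\mathbb F_q^m$ of degree at most $k$ under affine changes of source and target, in time $q^{O(n+m)}$.*

*Polynomials may be compared formally or as functions. The acting group may be replaced by any subgroup given by generators, at a further cost polynomial in their number.*

*Proof.* Let $p$ be the characteristic. A tensor product over $\mathbb F_q$ is a quotient of the tensor product over $\mathbb F_p$. For the first problem, apply Theorem 3.1 with $V$ the sum of the $k$ factors.

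For the other two, let $V$ be the sum of $\mathbb F_q^m$ and the space of affine functions on $\mathbb F_q^n$, with $m=1$ in the second problem. Polynomial maps, and the functions they define, form quotients of summands of $V^{\otimes(k+1)}$. Translations of the target act affinely on them. In each case the group acts faithfully on a set of polynomial size. □

In particular, affine equivalence of Boolean functions of bounded degree can be decided in time polynomial in the length of their truth tables.

Our last application extends the result of Qiao and Zhang from groups to groups with a cohomology class. It uses their theorem as stated in [24]: the coset of all isomorphisms between two groups given by multiplication tables can be computed in polynomial time.

**Corollary 5.2.** *Fix $k$. Given groups $G,G'$ by multiplication tables, an integer $m$ in unary, and cocycles representing classes in $H^k(G,\mathbb Z/m)$ and $H^k(G',\mathbb Z/m)$, we can decide in polynomial time whether some isomorphism carries one class to the other.*

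*Proof.* By [19], this is a transporter problem for $\mathrm{Aut}(G)$. We treat the primes $p$ dividing $|G|$ in turn. Split the current coset into at most $|G|$ cosets of the stabiliser of a Sylow $p$-subgroup $P$, and reunite the answers afterwards.

Restriction embeds the $p$-part $C$ of $H^k(G,\mathbb Z/m)$ in $H^k(P,\mathbb Z/m)$, whose composition factors occur in $H^k(P,\mathbb F_p)$. Let $V$ be the sum of the factors of the lower exponent-$p$ central series of $P$, so that $|V|=|P|$. The cohomology ring of an elementary abelian group is generated by the classes of degree one and their Bocksteins. The Lyndon–Hochschild–Serre spectral sequence then shows that $H^k(P,\mathbb F_p)$ has degree at most $k$ over $V$. Apply Theorem 3.1 along the series $C\supseteq pC\supseteq p^2C\supseteq\cdots$. □

## 6 Discussion

The exponent in Theorem 3.1 grows with $k$, and we have not tried to optimise it. Each level of the induction tries every vector as a pebble, so the argument cannot give an exponent independent of $k$. In particular, it does not give a polynomial-time test for the linear equivalence of arbitrary functions on $\mathbb F_q^n$.

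A second question concerns subspaces of tensors. A space of $n\times n$ matrices can have dimension of order $n^2$, and then its coefficient space is too large to serve as a leg. We do not know whether equivalence of such spaces can be decided in time $q^{O(n)}$. It would also be interesting to replace Proposition 2.5 by an argument that avoids the classification of finite simple groups.
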